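\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Pol}{\mathcal{P}}
\newcommand{\W}{\mathcal{W}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\mm}{\mathfrak{m}}
\newcommand{\Rel}{\operatorname{Rel}}
\newcommand{\Sing}{\operatorname{Sing}}
\newcommand{\lead}{\operatorname{lead}}

\title{The trade-off between function and Jacobian evaluations\\ in linearly implicit methods}
\author{Claude}
\date{Autonomous unpublished manuscript}

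\begin{document}
\maketitle

\begin{abstract}
Linearly implicit methods advance the solution of a differential equation by
combining values of the vector field with values of its Jacobian. They include
Rosenbrock and exponential Rosenbrock schemes. The number of evaluations that
such a method needs for a given order $p$ has been known only between a linear
and a quadratic bound.

This paper determines that number, up to a constant factor, for every budget
$m\le p$ of Jacobians, with unrestricted linear algebra. The least total number
of evaluations per step is $\Theta\bigl(p^2/(m+\sqrt p)\bigr)$. When
$\sqrt p\ll m\ll p$ it is asymptotic to $p^2/(4m)$. Thus up to $\sqrt p$
Jacobians save at most a constant factor, and a cost linear in $p$ requires a
number of Jacobians proportional to $p$. If one Jacobian costs as much as
$\kappa\ge1$ function values, the optimal cost of a step is
$\Theta\bigl(p\min\{\sqrt\kappa,\sqrt p\}\bigr)$. The barrier comes from a
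growth estimate for spaces of polynomials under multiplication and
integration. Matching schemes are constructed explicitly.
\end{abstract}

\noindent\textbf{Keywords:} Rosenbrock methods, linear implicitness, order
barriers, Jacobian evaluations.\\
\textbf{MSC:} 65L05, 65L06, 65L20, 65Y20.

\section{Introduction}

We study one-step methods for the initial value problem
\begin{equation}\label{eq:ode}
y'=f(y),\qquad y(0)=y_0\in\R^d .
\end{equation}
In many applications the cost of a step is dominated by evaluations of $f$ and
of its Jacobian $f'$. A basic question about any family of methods is therefore
how many evaluations it needs to reach a given order.

Explicit Runge--Kutta schemes use $f$ alone. Rosenbrock \cite{Ros} brought the
Jacobian into the integration formula. In the form that is now standard
\cite[Section IV.7]{HW}, a step with $s$ stages and $J=f'(y_0)$ is
\begin{equation}\label{eq:ros}
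(I-h\gamma_{ii}J)\,k_i=hf\Bigl(y_0+\sum_{j<i}\alpha_{ij}k_j\Bigr)
+hJ\sum_{j<i}\gamma_{ij}k_j,\qquad y_1=y_0+\sum_{i=1}^s b_ik_i .
\end{equation}
Rosenbrock's original formulation allows a new Jacobian at every stage.
Generalized Runge--Kutta methods \cite{vdH} have rational functions of $hJ$ as
coefficients, exponential Rosenbrock methods \cite{HOS} have entire functions
of $hJ$, and W-methods \cite{SW} replace $J$ by an arbitrary matrix. A survey is
given in \cite{Lang}.

The attainable order of these methods has been investigated since the 1970s.
N{\o}rsett and Wolfbrandt \cite{NW} proved a barrier for rational
approximations with real poles, which limits the order of \eqref{eq:ros} to
$s+1$. Kaps and Wanner \cite{KW} constructed Rosenbrock methods of orders five
and six, and Luan and Ostermann \cite{LO} constructed exponential Rosenbrock
methods of order five. For explicit Runge--Kutta schemes, Butcher's barriers
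\cite{B65,B75,B85} determine the minimal number of stages up to order eight; see
\cite{Step} for order ten. At general order $p$, Gragg's extrapolation
\cite{Gragg} uses $p^2/4+1$ stages for even $p$, and the recent construction of
He and Huang \cite{HH} has the same leading term. At the other extreme, Newton
linearization with a fresh Jacobian along the whole step doubles the order in
each iteration, as in the power series algorithms of Brent and Kung \cite{BK}.
We know of no published superlinear barrier for any of these families, and of
no result on how many function values a given number of Jacobians can save.

In this paper we answer both questions. Let $n(p,m)$ be the least number of
function evaluations of a method of order $p$ that evaluates at most $m$
Jacobians, at points of its choice, and may use them in arbitrary matrix
functions. We prove that, with absolute constants,
\begin{equation}\label{eq:main}
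n(p,m)+m=\Theta\!\left(\frac{p^2}{m+\sqrt p}\right)\quad(0\le m\le p),
\qquad
n(p,m)\sim\frac{p^2}{4m}\quad(\sqrt p\ll m\ll p).
\end{equation}
The dependence on $m$ has a threshold at $\sqrt p$. Below it, Jacobians do not
change the growth rate $p^{3/2}$. In particular, Rosenbrock, W- and exponential
Rosenbrock methods with $s$ stages have order $O(s^{2/3})$. Above it, the number
of function evaluations is inversely proportional to the number of Jacobians.

Several ingredients have precedents. Bounding the number of stages by two
mutually orthogonal spaces of stage vectors goes back to Butcher \cite{B65},
and is used for weak stage order in \cite{BKSS}. Our growth estimate is a
noncommutative relative of Gotzmann's persistence theorem \cite{Gotz}. The
constructions use Newton linearization \cite{BK}, multiplication of polynomials
by evaluation and interpolation \cite{Toom}, multi-point Taylor expansions
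\cite{LT}, and the duality behind Butcher's simplifying assumption $D$
\cite[Section IV.5]{HW}. Apart from textbook facts, everything we need is proved
below.

Section~\ref{sec:schemes} defines the class of schemes. Section~\ref{sec:conditions}
extracts a set of order conditions in which the Jacobians give no advantage,
and Section~\ref{sec:barrier} derives the barrier from them.
Section~\ref{sec:methods} constructs schemes that attain it. The two bounds are
combined in Section~\ref{sec:optimal}. Linear stability is treated in
Section~\ref{sec:stability}, and Section~\ref{sec:discussion} discusses what
remains open.

\section{Linearly implicit schemes with several Jacobians}\label{sec:schemes}

We count every evaluation of $f$ or $f'$ as a stage, and we do not count linear
algebra.

\begin{definition}[Linearly implicit scheme]\label{def:scheme}
Split $\{1,\dots,n+m\}$ into a set $\cF$ of $n$ function stages and a set $\cJ$
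of $m$ Jacobian stages. One step applied to \eqref{eq:ode} computes
\begin{subequations}\label{eq:scheme}
\begin{align}
Y_i&=y_0+\sum_{j\in\cF,\ j<i}a_{ij}(Z)\,F_j,\qquad i=1,\dots,n+m,\\
F_i&=hf(Y_i)\quad(i\in\cF),\qquad Z_i=hf'(Y_i)\quad(i\in\cJ),\\
y_1&=y_0+\sum_{j\in\cF}b_j(Z)\,F_j .
\end{align}
\end{subequations}
Here $a_{ij}$ is a power series in the noncommuting variables $Z_l$ with
$l\in\cJ$, $l<i$, and $b_j$ is a power series in all the $Z_l$. These series
converge for small arguments, and their coefficients are real constants.
The scheme has order $p$ if $y_1-y(h)=O(h^{p+1})$ for every $d$, every smooth
$f$ and every $y_0$. We denote by $n(p,m)$ the least $n$ among the schemes of
order $p$ with at most $m$ Jacobian stages.
\end{definition}

\begin{remark}[Methods covered]\label{rem:covered}
Solving \eqref{eq:ros} for the $k_i$ gives a scheme \eqref{eq:scheme} with
$m=1$ and $n\le s$. Generalized Runge--Kutta and exponential Rosenbrock methods
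also have $m=1$, and so does a W-method when it is given the exact Jacobian.
Rosenbrock's original methods have $m\le s$. The case $m=0$ consists of the
explicit Runge--Kutta schemes.
\end{remark}

\begin{remark}[Polynomial coefficients]\label{rem:poly}
Since $F_j$ and $Z_l$ are $O(h)$, deleting all terms of degree at least $p$ from
the $a_{ij}$ and $b_j$ preserves order $p$.
\end{remark}

Throughout, $\Pol_k$ is the space of polynomials in $t$ of degree at most $k$,
and $V$ is the integration operator $(Vq)(t)=\int_0^tq(\tau)\,d\tau$. A
polynomial also stands for the operator of multiplication by it.

\section{Order conditions}\label{sec:conditions}

The Jacobian stages of a scheme sample at most $m$ instants of time. We test
the scheme on problems whose coupling vanishes at those instants.

\subsection{Triangular systems}

Fix $m$. Consider words in two noncommuting letters, the first of weight $1$
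and the second of weight $m+1$. The weight of a word is the sum of the weights
of its letters. The weight of a linear combination $O$ of words is the largest
weight that occurs in it.

\begin{definition}[Triangular system]\label{def:system}
A triangular system of type $(p,m)$ and size $s$ consists of a real matrix
$C=\operatorname{diag}(c_1,\dots,c_s)$, a strictly lower triangular matrix
$X\in\R^{s\times s}$, vectors $v,\beta\in\R^s$, and a real polynomial $\omega$
of degree $m$. We require that $\omega(c_j)=0$ for at most $m$ indices $j$, and
that
\begin{equation}\label{eq:oc}
\beta^TO(C,X)\,v=\int_0^1\omega(t)\,\bigl(O(t,V\omega)\,1\bigr)(t)\,dt
\quad\text{for all $O$ of weight at most $p-m-1$.}
\end{equation}
The numbers $c_j$ are called nodes.
\end{definition}

\begin{theorem}[Necessary order conditions]\label{thm:oc}
A scheme \eqref{eq:scheme} of order $p$ gives rise to a triangular system of
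type $(p,m)$ and size at most $n+m$.
\end{theorem}

\begin{proof}
Put $c_i=\sum_ja_{ij}(0)$ and $\omega(t)=\prod_{j\in\cJ}(t-c_j)$. Choose
monomials $g_1,\dots,g_r$ and set $E_l=\sum_{i\le l}(\deg g_i+m+1)$. Assume
$E_r\le p$. Apply the scheme, with zero initial values, to
\begin{equation}\label{eq:test}
\tau'=1,\qquad u_l'=\omega(\tau)\,g_l(\tau)\,u_{l-1}\quad(l=1,\dots,r),
\qquad u_0\equiv1 .
\end{equation}
All Jacobians of \eqref{eq:test} are strictly lower triangular, so the series
in \eqref{eq:scheme} terminate.

Consider the vectors whose components are polynomials in $h$, of degree at most
$1$ for $\tau$ and at most $E_l$ for $u_l$. If $Y$ belongs to this class, then
so does $hf(Y)$, and $hf'(Y)$ maps the class into itself. Hence $y_1$ belongs to
the class, as does the exact solution. Their difference is $O(h^{p+1})$ and has
degree at most $p$, so it vanishes identically. We may therefore take $h=1$.

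The $\tau$-row of each $Z_j$ is zero, so the $\tau$-component of $Y_i$ is $c_i$.
Let $U^{(l)}$ be the vector of the $u_l$-components of all stages, and let
$U^{(0)}=v=(1,\dots,1)^T$. For $j\in\cJ$ we have $\omega(c_j)=0$. Thus only the
$\tau$-column of $Z_j$ can be nonzero, and its $u_l$-entry is
$\omega'(c_j)g_l(c_j)U^{(l-1)}_j$. Consequently every product of two Jacobians
vanishes, and $Z_jF_i$ equals this column for every $i\in\cF$. For $j\in\cF$ the
$u_l$-entry of $F_j$ is $\omega(c_j)g_l(c_j)U_j^{(l-1)}$.

Set $\lambda_j=\omega(c_j)$ for $j\in\cF$ and $\lambda_j=\omega'(c_j)$ for
$j\in\cJ$. We have shown that
\[
U^{(l)}=X\,g_l(C)\,U^{(l-1)},\qquad (y_1)_{u_r}=\beta^Tg_r(C)\,U^{(r-1)},
\]
where $X$ is strictly lower triangular, $X$ and $\beta$ depend only on the
scheme, and both the $j$th column of $X$ and $\beta_j$ are multiples of
$\lambda_j$. The exact value is
$u_r(1)=\int_0^1\omega g_r\,(V\omega)g_{r-1}\cdots(V\omega)g_1\,dt$. This is
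\eqref{eq:oc} for an arbitrary word, whose weight is $E_r-m-1$.

Finally, delete all indices with $\lambda_j=0$. This preserves \eqref{eq:oc}.
Among the remaining indices, only Jacobian stages can have $\omega(c_j)=0$.
\end{proof}

\subsection{Stage spaces}

For a triangular system define
\begin{equation}\label{eq:spaces}
R_k=\{O(C,X)v:\ \text{weight}(O)\le k\},\qquad
R_k^*=\{O(C,X)^T\beta:\ \text{weight}(O)\le k\},
\end{equation}
and put $k_1=\lfloor(p-1)/2\rfloor-m$.

\begin{lemma}[Passage to polynomials]\label{lem:rho}
For $0\le k\le k_1$, the rule $\rho\bigl(O(C,X)v\bigr)=O(t,V\omega)1$ defines a
linear map of $R_k$ onto $\Pol_k$. Its kernel $\cK_k$ is orthogonal to
$R^*_{k_1}$.
\end{lemma}

\begin{proof}
Let $O$ have weight at most $k$ and put $q=O(t,V\omega)1\in\Pol_k$. Suppose
$O(C,X)v=0$. Multiply $O$ on the left by the polynomial $\omega q$ in the first
letter. The product has weight at most $m+2k\le p-m-1$, so \eqref{eq:oc} gives
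$\int_0^1\omega^2q^2\,dt=0$ and $q=0$. Hence $\rho$ is well defined. It is onto
because $\rho(C^iv)=t^i$. If instead $q=0$, then \eqref{eq:oc} gives
$\beta^TO'(C,X)O(C,X)v=0$ for every $O'$ of weight at most $k_1$.
\end{proof}

\begin{lemma}[Transposition]\label{lem:transpose}
The spaces $R_k^*$ are the spaces $R_k$ of another triangular system of the same
type and size.
\end{lemma}

\begin{proof}
For the bilinear form $\int_0^1\omega gq\,dt$, multiplication by $t$ is
symmetric, and the adjoint of $V\omega$ is $g\mapsto\int_t^1\omega g\,d\tau$.
Transpose both sides of \eqref{eq:oc} and substitute $1-t$ for $t$. The result
is \eqref{eq:oc} for the data $I-C$, $X^T$, $\beta$, $v$, $\omega(1-t)$.
Reversing the order of the indices makes $X^T$ strictly lower triangular.
\end{proof}

\section{The order barrier}\label{sec:barrier}

We show that the spaces $R_k$ grow quickly. If they grew slowly, many stages
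would keep their role as $k$ increases. Only a few of these stages can share a
node, because $C$ is diagonal. They can occupy only a few distinct nodes,
because $X$ is triangular. The second claim is the main step. It concerns
polynomials alone, and we prove it first.

\subsection{Singular points of a tuple of polynomials}

The operators $t$ and $V$ satisfy
\begin{equation}\label{eq:jordan}
tV-Vt=V^2 .
\end{equation}
Let $\W$ be the real algebra with generators $t,V$ and the single relation
\eqref{eq:jordan}. It acts on $\R[t]$, and $V$ acts injectively. Let $\W_l$ be the
span of the products of at most $l$ generators. The monomials $V^bt^a$ with
$a+b\le l$ form a basis of $\W_l$, and so do the monomials $t^aV^b$. The
two-sided ideal $V\W=\W V$ has quotient $\R[t]$. We write $\bar A$ for the image
of $A\in\W$ in this quotient.

For a tuple $Q=(q_1,\dots,q_\nu)$ of polynomials and $l\ge0$, put
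\[
N_l(Q)=\sum_j\W_l\,q_j,\qquad
\Rel_l(Q)=\Bigl\{L\in\W_l^\nu:\ \sum_jL_jq_j=0\Bigr\},
\]
and let $N_{-1}(Q)=0$. Since $V$ is injective,
\[
\Delta_l(Q):=\dim N_l(Q)-\dim N_{l-1}(Q)=\dim\bigl(N_l(Q)/VN_{l-1}(Q)\bigr).
\]

\begin{definition}[Singular points and flatness]
The set $\Sing_l(Q)$ consists of those $c\in\R$ for which the vectors
$\bar L(c)$, $L\in\Rel_l(Q)$, do not span $\R^\nu$. Equivalently, there is a
nonzero linear functional $\psi_c$ on $N_l(Q)$ with
\begin{equation}\label{eq:char}
\psi_c(Aq_j)=\bar A(c)\,\psi_c(q_j)\qquad(A\in\W_l,\ 1\le j\le\nu).
\end{equation}
The tuple is flat at $l$ if $\Delta_l(Q)=\Delta_{l-1}(Q)$. For the empty tuple,
$N_l=0$ and $\Sing_l=\emptyset$.
\end{definition}

The sets $\Sing_l(Q)$ decrease as $l$ increases. Take $r$ distinct singular
points and let $i\le l$. The corresponding functionals vanish on $VN_{i-1}(Q)$.
Using Lagrange polynomials of degree at most $i$ for $A$ in \eqref{eq:char}, we
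see that
\begin{equation}\label{eq:indep}
\text{their restrictions to $N_i(Q)$ span a space of dimension at least }
\min\{r,i+1\}.
\end{equation}

\begin{lemma}[Most levels are flat]\label{lem:flat}
Let $Q$ have entries in $\Pol_K$, and let $\delta\ge1$ be an integer with
$K+2\delta\le\delta^2$. Then $|\Sing_l(Q)|\le\delta$ for every $l\ge2\delta$, and
$Q$ is flat at all but at most $\delta$ of these levels.
\end{lemma}

\begin{proof}
We have $N_{2\delta-1}\subset\Pol_{K+2\delta-1}$, so
$\Delta_\delta+\dots+\Delta_{2\delta-1}\le\delta^2$. Hence
$\Delta_{l_0}\le\delta$ for some $l_0$ with $\delta\le l_0<2\delta$. By
\eqref{eq:indep}, $|\Sing_{l_0}|\le\delta$, and the same bound holds at all higher
levels.

Let $l>l_0$ and choose $c\notin\Sing_l$. A functional that vanishes on
$(t-c)N_{l-1}+VN_{l-1}$ satisfies \eqref{eq:char}, by induction on the number of
factors in $A$. Therefore this subspace is all of $N_l$. As $tV=V(t+V)$,
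multiplication by $t-c$ induces a surjection
$N_{l-1}/VN_{l-2}\to N_l/VN_{l-1}$. So $\Delta_l\le\Delta_{l-1}$. A nonincreasing
sequence of nonnegative integers that starts at $\Delta_{l_0}\le\delta$ drops at
most $\delta$ times.
\end{proof}

\subsection{The cost of a new singular point}

At a flat level $l$, each singular point created by enlarging a tuple costs
almost $l$ dimensions.

\begin{lemma}[New singular points]\label{lem:new}
Let $Q$ be a subtuple of $Q'$. Suppose that $Q'$ is flat at $l\ge1$ and that
$\Sing_l(Q')$ is finite. If $\Sing_l(Q')\setminus\Sing_l(Q)$ has $r$ elements,
then
\[
\dim N_l(Q')-\dim N_l(Q)\ \ge\ \sum_{i=0}^l\min\{r,i+1\}.
\]
\end{lemma}

\begin{proof}
Write $Q'=(q_1,\dots,q_\nu)$. Unless $Q$ is indicated, $N_i$, $\Rel_i$ and
$\Delta_i$ refer to $Q'$. Fix $c\in\Sing_l(Q')\setminus\Sing_l(Q)$ and put
$x=t-c$. The relation $xV-Vx=V^2$ is homogeneous, so $\W$ embeds in the ring
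$\cR$ of formal series $\sum\alpha_{ab}V^bx^a$. This ring is local. Its maximal
ideal $\mm$ consists of the series without constant term, and the constant term
of $A\in\W$ is $\bar A(c)$. The element $V$ is not a zero divisor, and
$\cR/V\cR=\R[[x]]$. Define the left modules
\[
\cN=\cR\cdot\Rel_l\subset\cR^\nu,\qquad M_c=\cR^\nu/\cN .
\]
Sending $\sum_jA_jq_j$, with $A_j\in\W_l$, to the class of $(A_1,\dots,A_\nu)$
gives a well-defined linear map $\theta_c:N_l\to M_c$. It commutes with $V$ on
$N_{l-1}$.

\emph{Step 1: $\cN$ has $\nu$ generators.} Let
$\overline{\Rel}_i\subset\Pol_i^\nu$ be the image of $\Rel_i$ modulo $V$. The
kernel of this reduction is $V\Rel_{i-1}$, because $V$ is injective on
polynomials. Hence
\[
\dim\overline{\Rel}_i=\dim\Rel_i-\dim\Rel_{i-1}=\nu(i+1)-\Delta_i .
\]
The vector space $\cN/\mm\cN$ is spanned by the image of $\Rel_l$, and
$x\Rel_{l-1}+V\Rel_{l-1}$ maps to zero in it. Multiplication by $x$ is injective
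on $\overline{\Rel}_{l-1}$. By flatness,
\[
\dim\cN/\mm\cN\le\dim\overline{\Rel}_l-\dim\overline{\Rel}_{l-1}
=\nu-\Delta_l+\Delta_{l-1}=\nu .
\]
Nakayama's lemma \cite[\S4]{Lam} says that elements of a finitely generated
module over a local ring generate it as soon as they generate it modulo $\mm$.
So $\cN=\sum_{i=1}^\nu\cR L^{(i)}$ for some $L^{(i)}\in\cN$.

\emph{Step 2: $V$ is injective on $M_c$.} Since $\Sing_l(Q')$ is finite, some
$\nu$ elements of $\overline{\Rel}_l$ have a nonzero determinant. They lie in the
$\R[[x]]$-span of the $\nu$ vectors $\bar L^{(i)}$, which are therefore linearly
independent over $\R[[x]]$. Suppose that $Vz=\sum_iA_iL^{(i)}$ with
$z\in\cR^\nu$. Reduction modulo $V$ gives $\bar A_i=0$, that is, $A_i=VA_i'$.
Cancelling $V$ shows that $z\in\cN$.

\emph{Step 3: $\theta_c$ vanishes on $N_l(Q)$.} As $c\notin\Sing_l(Q)$, there is
a square matrix with rows in $\Rel_l(Q)$ that is invertible modulo $\mm$. It is
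then invertible over $\cR$. It annihilates the column of the elements
$\theta_c(q)$, $q\in Q$, so these elements are zero.

\emph{Step 4: counting.} Let $\theta:N_l\to\bigoplus_cM_c$ collect the maps
$\theta_c$ of all $r$ points, and put $H_i=\theta(N_i)$. Each $\psi_c$ factors
through $\theta_c$. Indeed, the functional on $\cR^\nu$ that pairs the constant
terms with the numbers $\psi_c(q_j)$ vanishes on $\cN$. Step~2 and
\eqref{eq:indep} now give
\[
\dim H_i-\dim H_{i-1}=\dim(H_i/VH_{i-1})\ge\min\{r,i+1\},\qquad0\le i\le l .
\]
By Step~3, $H_l$ is a quotient of $N_l(Q')/N_l(Q)$. Summing over $i$ completes
the proof.
\end{proof}

Together, the two lemmas limit the number of nodes in a triangular family.

\begin{theorem}[Few distinct nodes]\label{thm:nodes}
Let $\delta\ge1$ be an integer with $K+2\delta\le\delta^2$. Let
$q_1,\dots,q_\nu\in\Pol_K$, let $c_1,\dots,c_\nu$ be distinct real numbers, and
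let $\varphi_1,\dots,\varphi_\nu$ be linear functionals on $\Pol_{K+4\delta}$.
Suppose that, for all $A\in\W_{4\delta}$,
\begin{equation}\label{eq:tri}
\varphi_i(Aq_j)=0\quad(i<j),\qquad\varphi_j(Aq_j)=\bar A(c_j).
\end{equation}
Then $\nu\le2\delta$.
\end{theorem}

\begin{proof}
Put $Q_j=(q_j,\dots,q_\nu)$. The functional $\varphi_j$ shows that
$c_j\in\Sing_l(Q_j)$ for all $l\le4\delta$. By Lemma~\ref{lem:flat}, each $Q_j$
is flat at no fewer than $\delta$ of the $2\delta$ levels
$2\delta,\dots,4\delta-1$. So there is one such level $l$ at which at least
$\nu/2$ of the $Q_j$ are flat.

List these flat tuples in increasing order, preceded by the empty tuple. Let
$r_1,r_2,\dots$ be the numbers of points of $\Sing_l$ that belong to a tuple but
not to its predecessor. Then $r_i\le\delta$. Each $c_j$ with $Q_j$ flat is
counted when it first appears, so $\sum_ir_i\ge\nu/2$. By Lemma~\ref{lem:new},
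the $i$th step increases $\dim N_l$ by at least
$r_i(l+2-\delta)\ge r_i(\delta+2)$. All these spaces lie in $\Pol_{K+l}$, hence
\[
(\delta+2)\,\nu/2\le K+l+1\le K+4\delta\le\delta(\delta+2).\qedhere
\]
\end{proof}

\subsection{Growth of the stage spaces}

We return to a triangular system of type $(p,m)$, and we fix
\begin{equation}\label{eq:delta}
\delta=\lceil\sqrt p\,\rceil+1,\qquad W=m+4\delta .
\end{equation}
The leading index of a nonzero vector is the position of its first nonzero
entry. For a subspace $S$, the set $\lead(S)$ of leading indices of its nonzero
vectors has $\dim S$ elements.

\begin{lemma}[Growth]\label{lem:growth}
If $k\ge0$ and $k+W\le k_1$, then
\[
D:=\dim R_{k+W}-\dim R_k\ \ge\ \frac{(k+1)\,W}{m+6\delta}.
\]
\end{lemma}

\begin{proof}
Let $E$ be the set of $j\in\lead(R_k)\setminus\lead(\cK_{k+W})$ with
$\omega(c_j)\ne0$. By Lemma~\ref{lem:rho},
$\dim\cK_{k+W}=\dim R_{k+W}-(k+W+1)$. Therefore
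\begin{equation}\label{eq:E}
|E|\ge k+W+1-D-m\ge k+1-D .
\end{equation}

\emph{At most $D/W$ indices in $E$ share a node.} Choose $l$ with
$k<l\le k+W$ and $\dim R_l-\dim R_{l-1}\le D/W$. Fix a node $c$, and put
$I_c=\{j:c_j=c\}$ and $H=R_{l-1}\cap\ker(C-c)$. Vectors in $H$ are supported on
$I_c$. They lie in $\cK_{l-1}$, since $\rho((C-c)x)=(t-c)\rho(x)$. Restriction
to the coordinates in $I_c$ annihilates the subspace $(C-c)R_{l-1}$ of $R_l$,
which has dimension $\dim R_{l-1}-\dim H$. So the restriction of $R_l$ has
dimension at most $D/W+\dim H$. Its leading indices include the two disjoint
sets $E\cap I_c$ and $\lead(H)$. Hence $|E\cap I_c|\le D/W$.

\emph{At most $2\delta$ distinct nodes occur in $E$.} For $j\in E$ choose
$x_j\in R_k$ with leading index $j$ and $j$th entry $1$. Since
$j\notin\lead(\cK_{k+W})$, the $j$th coordinate is, on $\cK_{k+W}$, a linear
combination of the earlier ones. So there is a vector $\zeta_j$ orthogonal to
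$\cK_{k+W}$, with $j$th entry $1$ and all later entries $0$. Define a functional
$\varphi_j$ on $\Pol_{k+W}$ and a polynomial $q_j\in\Pol_{k+m}$ by
\[
\varphi_j(\rho(x))=\zeta_j^Tx/\omega(c_j)\quad(x\in R_{k+W}),\qquad
q_j=\omega\,\rho(x_j).
\]
By \eqref{eq:jordan}, $[t,V^b]=bV^{b+1}$. For $b\ge1$, the operator $V^b\omega$
is thus $1/(b-1)!$ times the $(b-1)$-fold commutator of $t$ with $V\omega$, an
expression of weight $m+b$. Expand $A\in\W_{4\delta}$ in the monomials $t^aV^b$.
This gives $A\omega=O(t,V\omega)$, where $O$ has weight at most $W$ and the part
of $O$ free of the second letter is $\bar A\omega$. The matrix $O(C,X)$ is lower
triangular with diagonal entries $\bar A(c_j)\omega(c_j)$, and
\[
\varphi_i(Aq_j)=\zeta_i^TO(C,X)\,x_j/\omega(c_i).
\]
The supports of $\zeta_i$ and $x_j$ now give \eqref{eq:tri} for $i,j\in E$. Keep
one index for each distinct node, and apply Theorem~\ref{thm:nodes} with
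$K=k+m$. Its hypothesis holds because $K+1\le p\le(\delta-1)^2$.

The two claims give $|E|\le2\delta D/W$. Combining this with \eqref{eq:E} proves
the lemma.
\end{proof}

Summing the growth on both sides of \eqref{eq:oc} yields the barrier. We write
$x_+=\max\{x,0\}$.

\begin{theorem}[Order barrier]\label{thm:lower}
For all $p\ge1$ and $m\ge0$, with $\delta=\lceil\sqrt p\,\rceil+1$,
\begin{equation}\label{eq:lower}
n(p,m)+m\ \ge\ \frac{(p/2-3m-9\delta)_+^2}{m+6\delta}-p .
\end{equation}
\end{theorem}

\begin{proof}
The right side does not increase with $m$, so it suffices to treat a scheme with
exactly $m$ Jacobian stages. We may assume $p/2-3m-9\delta>0$. Take the system of
Theorem~\ref{thm:oc}, of size $s\le n+m$. Let $i_1=\lfloor k_1/W\rfloor$, and add
the inequalities of Lemma~\ref{lem:growth} for $k=0,W,\dots,(i_1-1)W$. Since
$k_1-2W\ge p/2-3m-9\delta>0$, we obtain
\[
\dim R_{k_1}\ge\frac{W^2\,i_1(i_1-1)}{2(m+6\delta)}
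\ge\frac{(k_1-2W)^2}{2(m+6\delta)}
\ge\frac{(p/2-3m-9\delta)^2}{2(m+6\delta)} .
\]
By Lemma~\ref{lem:transpose} the same bound holds for $\dim R^*_{k_1}$. The
orthogonality in Lemma~\ref{lem:rho} gives
$s\ge\dim R_{k_1}-(k_1+1)+\dim R^*_{k_1}$, and $k_1+1\le p$.
\end{proof}

\section{Schemes that attain the barrier}\label{sec:methods}

Scale the step to $t\in[0,1]$, and put $\eta(t)=y(th)$ and $B(t)=hf'(\eta(t))$.
Then $\eta'=hf(\eta)$, and there are expansions
\begin{equation}\label{eq:expansions}
\eta(t)=y_0+\sum_{j\ge1}h^jt^j\eta_j,\qquad B(t)=\sum_{j\ge0}h^{j+1}t^jB_j .
\end{equation}
All expansions are asymptotic, and all $O$-terms are uniform in $t$. A vector is
\emph{known} if it is a combination of the $F_j$ computed so far, with
coefficients as in Definition~\ref{def:scheme}. An \emph{approximation of
accuracy $k$} is a function $u=\eta+O(h^k)$ such that $u(0)=y_0$ and $u-y_0$ is
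known. The constant $y_0$ has accuracy $1$. Interpolation always uses fixed
distinct points of $[0,1]$, so it preserves $O$-terms. By Taylor's theorem, if
$u$ has accuracy $k$ and $z=O(h^k)$, then
\begin{equation}\label{eq:lin}
hf(u+z)-hf(u)=Bz+O(h^{2k+1}).
\end{equation}

\subsection{Linearized sweeps}

Given an approximation $u$ of accuracy at least $g$, evaluate $hf'(u(x))$ at $g$
points $x$, and let $L(t)$ be the matrix polynomial of degree less than $g$ that
interpolates these values. For $g=0$ put $L=0$. We call $L$ a \emph{$g$-point
Jacobian}. By \eqref{eq:expansions},
\begin{equation}\label{eq:L}
B-L=O(h^{g+1}),\qquad\text{and the coefficient of $h^j$ in $L$ has degree at
most $j-1$.}
\end{equation}
If $v$ is a known polynomial, then the solution
$z=\sum_{i\ge0}(VL)^iVv$ of $z'=Lz+v$, $z(0)=0$, is known without further
evaluations.

\begin{lemma}[One sweep]\label{lem:sweep}
With a $g$-point Jacobian, $k+g$ function evaluations raise the accuracy from
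$k\ge\max\{g,1\}$ to $k+g+1$.
\end{lemma}

\begin{proof}
Let $v$ interpolate $hf(u)-L(u-y_0)$ at $k+g$ points. By \eqref{eq:lin} and
\eqref{eq:L},
\[
hf(u)-L(u-y_0)=\eta'-L(\eta-y_0)+O(h^{k+g+1}).
\]
The coefficient of $h^j$ in $\eta'-L(\eta-y_0)$ has degree at most $j-1$. So
interpolation reproduces this function up to $O(h^{k+g+1})$. If $z'=Lz+v$ and
$z(0)=0$, then $y_0+z$ has accuracy $k+g+1$.
\end{proof}

These sweeps become more expensive as $k$ grows. Beyond $k=p/2$ we can make them
cheaper again, because only the value at $t=1$ is required.

\begin{lemma}[Final sweeps]\label{lem:final}
Suppose that a $g$-point Jacobian and an approximation of accuracy $k$ are
available, where $p/2\le k\le p$. Put $\ell_0=p+1-k$. Then $y(h)$ can be computed
up to $O(h^{p+1})$ with at most $\ell_0^2/(2g+2)+\ell_0+2p+1$ further function
evaluations.
\end{lemma}

\begin{proof}
In this proof $\equiv$ denotes equality up to $O(h^{p+1})$. Replace $u$ by its
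interpolant at $p+1$ points that include $0$. The accuracy is still $k$, and
$e=\eta-u$ agrees up to $O(h^{p+1})$ with a polynomial of degree at most $p$. By
\eqref{eq:lin}, $hf(u)-u'\equiv e'-Be$. So $2p+1$ evaluations give a known
polynomial $r=O(h^k)$ with $r\equiv hf(u)-u'$.

Let $\Phi'=-\Phi B$ and $\Phi(1)=I$. The coefficient of $h^j$ in $\Phi$ has
degree at most $j$, and $e(1)\equiv\int_0^1\Phi r\,dt$. Call a known polynomial
\emph{$\ell$-admissible} if it has degree less than $\ell$ and is
$O(h^{p+1-\ell})$. The $L^2(0,1)$ projection $v$ of $r$ onto $\Pol_{\ell_0-1}$ is
$\ell_0$-admissible. Moreover $\int_0^1\Phi r\equiv\int_0^1\Phi v$, because
$\Phi$ equals a polynomial of degree less than $\ell_0$ up to $O(h^{\ell_0})$.

Now let $v$ be $\ell$-admissible with $1\le\ell\le\ell_0$, and solve $z'=Lz+v$,
$z(0)=0$. Differentiating $\Phi z$ gives
\[
\int_0^1\Phi v\,dt=z(1)+\int_0^1\Phi\,w\,dt,\qquad w=(B-L)z .
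\]
By \eqref{eq:L}, the coefficient of $h^{p+1-\ell+j}$ in $z$ has degree at most
$\ell+j$, and so does the same coefficient in $\Phi w$. Only $j\le\ell-1$
matters. Hence the $\ell$-point Gauss rule, with nodes $x_i$ and weights
$\sigma_i$, gives $\int_0^1\Phi w\equiv\sum_i\sigma_i\Phi(x_i)w(x_i)$. Each value
of $w$ costs one function evaluation, since \eqref{eq:lin} gives
\[
w\equiv hf(u+z)-u'-r-Lz .
\]
Put $\ell^+=\ell-g-1$, so that $w=O(h^{p+1-\ell^+})$. If $\ell^+\le0$, the
remaining integral is negligible. Otherwise let $P_a$ be the orthonormal
Legendre polynomials on $[0,1]$, and use the computed values of $w$ to form
\[
v^+(t)=\sum_{a<\ell^+}P_a(t)\sum_i\sigma_iP_a(x_i)\,w(x_i).
\]
This polynomial is $\ell^+$-admissible. Since $\Phi$ equals a polynomial of degree
less than $\ell^+$ up to $O(h^{\ell^+})$, we have
$\int_0^1\Phi v^+\equiv\sum_i\sigma_i\Phi(x_i)w(x_i)$.

Repeat the step with $v^+$, and add all the values $z(1)$ to $u(1)$. These steps
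use $\sum_{i\ge0}(\ell_0-i(g+1))_+\le\ell_0^2/(2g+2)+\ell_0$ evaluations.
\end{proof}

\subsection{Schemes with many Jacobians}

A $g$-point Jacobian can be formed only after accuracy $g$ has been reached. A
small part of the Jacobian budget suffices to get there.

\begin{theorem}[Many Jacobians]\label{thm:many}
For all $p,m\ge1$ we have $n(p,m)\le p^2/(4m)+O(p)$, with an absolute implied
constant.
\end{theorem}

\begin{proof}
The function $n(p,m)$ does not increase with $m$, so we may assume $p\ge8$ and
$m\le p/8$. Let $a\ge1$ be the least power of two with $a\ge m^2/p$. Put
$k_0=a-1$ and $g=m-2k_0$. Then $k_0<2m^2/p$, so that $g\ge m(1-4m/p)\ge m/2$.

First apply Lemma~\ref{lem:sweep} at the accuracies $k=1,3,7,\dots$ below $k_0$,
each time with a new $k$-point Jacobian. This reaches accuracy $\max\{k_0,1\}$
with at most $k_0$ Jacobians and $2k_0$ function evaluations.

Next form a $k_0$-point Jacobian, and sweep until the accuracy is at least $g$.
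Each sweep gains $a$ orders and costs at most $m$ evaluations. The total is at
most $m^2/a+m\le p+m$.

Now form a $g$-point Jacobian. Altogether at most $m$ Jacobians have been used.
Sweep until the accuracy is at least $p/2$. The costs $k+g$ of these sweeps are
spaced $g+1$ apart and are less than $p/2+g$. Their sum is at most
\[
\frac{(p/2+2g+1)^2}{2(g+1)}=\frac{p^2}{8(g+1)}+O(p).
\]
Lemma~\ref{lem:final} finishes the step, with a cost bounded in the same way.
Finally,
\[
\frac{p^2}{4g}\le\frac{p^2}{4m}\Bigl(1+\frac{8m}{p}\Bigr)=\frac{p^2}{4m}+2p .
\qedhere
\]
\end{proof}

\subsection{Schemes with few Jacobians}

For $m<\sqrt p$ it is better to solve the linearized equation by differences of
function values. We show that this gains $\sqrt p$ orders for every $O(p)$
evaluations. Put
\[
g=\lceil\sqrt p\,\rceil,\qquad K=g^2+g-1,\qquad
T(t)=\sum_{j<g}h^{j+1}t^jB_j .
\]
Let $u\in\Pol_K$ have accuracy $k$, where $g\le k\le p$. In this subsection
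$\equiv$ denotes equality up to $O(h^{k+g})$, and all computations are carried
out up to such errors.

Let $e\in\Pol_K$ be the Taylor polynomial of $\eta$ of degree $K$, minus $u$.
Then $e=O(h^k)$ and $e(0)=0$. Also $\eta\equiv u+e$, as $K+1\ge k+g$. Define
$r\in\Pol_{K+g-1}$ by
\begin{equation}\label{eq:err}
e'=Te+r .
\end{equation}
By \eqref{eq:lin}, $r\equiv hf(u)-u'$. So $r$ is obtained from $K+g$ evaluations
and interpolation. For a known polynomial $z=O(h^k)$ of degree less than $g$, we
have $Tz\equiv hf(u+z)-hf(u)$ and $\deg Tz\le2g-2$. Reusing $2g-1$ of the points
at which $hf(u)$ is known, we conclude that
\begin{equation}\label{eq:product}
\text{the polynomial $Tz$ costs at most $2g$ function evaluations.}
\end{equation}

Fix $g$ distinct points $\xi\in[0,1]$. Put $\Omega(t)=\prod_\xi(t-\xi)$ and
$\cQ_b=\R[t]/(\Omega^b)$. An element of $\cQ_b$ is the same as a choice of $b$
Taylor coefficients at each $\xi$. We use $\cQ_b$ with coefficients in $\R^d$.

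\begin{lemma}[Simultaneous recursions]\label{lem:layers}
Let $S$ be a fixed real linear map of $\cQ_b$ with
$S(\Omega^l\cQ_b)\subset\Omega^{l+1}\cQ_b$ for all $l\ge0$. Let $v=O(h^k)$ be
known. Then $z=v+S(Tz)$ has a unique solution in $\cQ_b$. Both $z$ and $Tz$ can
be computed with at most $2gb$ function evaluations.
\end{lemma}

\begin{proof}
Write $z=\sum_{l<b}\Omega^lz_l$ with $\deg z_l<g$. The term $S(\Omega^iTz_i)$ is
divisible by $\Omega^{i+1}$. So $z_l$ is the coefficient of $\Omega^l$ in the
corresponding expansion of $v+\sum_{i<l}S(\Omega^iTz_i)$. This determines
$z_0,z_1,\dots$ in turn, all of them $O(h^k)$, with one product
\eqref{eq:product} each.
\end{proof}

We apply the lemma twice, first to the moments of $e$ and then to its
derivatives.

\begin{lemma}[One correction]\label{lem:correction}
At most $5g^2+4g$ function evaluations produce an approximation in $\Pol_K$ of
accuracy $k+g$.
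\end{lemma}

\begin{proof}
At each point $\xi$ write $T=\sum_aT_a(t-\xi)^a$. Then $T_a=O(h^{a+1})$. Put
\[
\mu_l=\int_0^\xi(t-\xi)^le\,dt,\qquad r_l=\int_0^\xi(t-\xi)^lr\,dt .
\]
The $r_l$ are known. From \eqref{eq:err} and integration by parts,
\begin{equation}\label{eq:moments}
\mu_l=-\frac1{l+1}\Bigl(r_{l+1}+\sum_aT_a\mu_{l+1+a}\Bigr),\qquad
e(\xi)=r_0+\sum_aT_a\mu_a .
\end{equation}
Set $\hat\mu_l=0$ for $l\ge g$, and define $\hat\mu_{g-1},\dots,\hat\mu_0$ by the
first formula in \eqref{eq:moments}. Then $\mu_l-\hat\mu_l=O(h^{k+g-l})$. This is
clear for $l\ge g$, and it follows for $l<g$ by downward induction. Hence
$e(\xi)\equiv r_0+\sum_aT_a\hat\mu_a$.

Let $z\in\cQ_g$ have the expansion $\sum_{l<g}\hat\mu_l(t-\xi)^{g-1-l}$ at each
$\xi$. The coefficient of $(t-\xi)^{g-1-l}$ in $Tz$ is
$\sum_aT_a\hat\mu_{l+a}$. The recursion for the $\hat\mu_l$ therefore reads
$z=v+S(Tz)$. Here $v$ is built from the $r_l$, and $S$ acts on the expansion at
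$\xi$ by
\[
(t-\xi)^j\mapsto-\frac{(t-\xi)^{j+1}}{g-1-j}\quad(j\le g-2),\qquad
(t-\xi)^{g-1}\mapsto0 .
\]
Lemma~\ref{lem:layers} gives $Tz$, and with it all the values $e(\xi)$, at a cost
of at most $2g^2$ evaluations.

Next let $S'$ act on $\cQ_{g+1}$ by $(t-\xi)^j\mapsto(t-\xi)^{j+1}/(j+1)$ at
each $\xi$. Let $v'\in\cQ_{g+1}$ have the constant expansion $e(\xi)$ at each
$\xi$. Equation \eqref{eq:err} gives
\[
e=(v'+S'r)+S'(Te)\qquad\text{in }\cQ_{g+1}.
\]
Lemma~\ref{lem:layers} computes the class of $e$ with at most $2g(g+1)$
evaluations. The class determines $e$, since $\deg e\le K<\deg\Omega^{g+1}$.

If $\hat e\equiv e$ is the computed polynomial, then $u+\hat e-\hat e(0)$ has
accuracy $k+g$. The total cost is at most $K+g+2g^2+2g(g+1)\le5g^2+4g$.
\end{proof}

\begin{theorem}[Few Jacobians]\label{thm:few}
For all $p\ge1$ and $m\ge0$ we have $n(p,m)\le5g^3+5g^2$, where
$g=\lceil\sqrt p\,\rceil$.
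\end{theorem}

\begin{proof}
Lemma~\ref{lem:sweep} with $L=0$ reaches accuracy $g$ with at most $g^2$
evaluations, and it produces a polynomial of degree less than $g$. At most $g$
applications of Lemma~\ref{lem:correction} then raise the accuracy above $p$.
Take $y_1=u(1)$.
\end{proof}

\section{The optimal number of evaluations}\label{sec:optimal}

The barrier and the constructions combine to prove \eqref{eq:main}.

\begin{theorem}[Function and Jacobian evaluations]\label{thm:main}
There are absolute constants $C_1,C_2>0$ such that, for all $p\ge1$ and
$0\le m\le p$,
\[
C_1\,\frac{p^2}{m+\sqrt p}\ \le\ n(p,m)+m\ \le\ C_2\,\frac{p^2}{m+\sqrt p}.
\]
If $m/\sqrt p\to\infty$ and $m/p\to0$, then $n(p,m)=(1+o(1))\,p^2/(4m)$.
\end{theorem}

\begin{proof}
The upper bound is Theorem~\ref{thm:few} for $m\le\sqrt p$ and
Theorem~\ref{thm:many} for $m>\sqrt p$.

For the lower bound we may assume that $p$ is large, because $n(p,m)\ge1$.
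Suppose first that $m+\sqrt p\le p/256$. Then $p/2-3m-9\delta\ge p/4$ and
$m+6\delta\le8(m+\sqrt p)$, so \eqref{eq:lower} gives
\[
n(p,m)+m\ge\frac{p^2}{128(m+\sqrt p)}-p\ge\frac{p^2}{256(m+\sqrt p)} .
\]
Otherwise $m\ge p/512$ and $p^2/(m+\sqrt p)\le256p$, and the term $m$ alone gives
the bound.

If $m/\sqrt p\to\infty$ and $m/p\to0$, then $\delta=o(m)$ and $p+m=o(p^2/m)$. In
this range \eqref{eq:lower} and Theorem~\ref{thm:many} have the same leading
term.
\end{proof}

\begin{corollary}[Methods with one Jacobian]
An $s$-stage Rosenbrock method, W-method, generalized Runge--Kutta method or
exponential Rosenbrock method has classical order $O(s^{2/3})$.
\end{corollary}

\begin{proof}
By Remark~\ref{rem:covered}, order $p$ implies $s\ge n(p,1)$.
\end{proof}

\begin{corollary}[Optimal cost of a step]
Suppose that one Jacobian costs $\kappa\ge1$ function evaluations. Then, uniformly
in $p$ and $\kappa$,
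\[
\min_{m\ge0}\ \bigl(n(p,m)+\kappa m\bigr)
=\Theta\bigl(p\,\min\{\sqrt\kappa,\sqrt p\}\bigr).
\]
\end{corollary}

\begin{proof}
For the upper bound take $m=\lceil p/\sqrt\kappa\,\rceil$ if $\kappa\le p$, and
$m=0$ otherwise. For the lower bound there are three cases. If $m\le\sqrt p$, the
cost is at least $C_1p^{3/2}/2$. If $\sqrt p<m\le p$, it is at least both
$C_1p^2/(2m)$ and $\kappa m$, hence at least their geometric mean
$p\sqrt{C_1\kappa/2}$. If $m>p$, it is at least $\kappa p$.
\end{proof}

\section{Linear stability}\label{sec:stability}

Apply a scheme with polynomial coefficients to $y'=\lambda y$. All $Z_l$ equal
$z=h\lambda$, and $y_1=R(z)y_0$ for a polynomial $R$. If the scheme has order
$p$, then $R(z)=e^z+O(z^{p+1})$.

Let $\hat R$ be any real rational function with $\hat R(z)=e^z+O(z^{p+1})$, and
put $\phi(z)=(\hat R(z)-R(z))/z=O(z^p)$. The first function stage of every
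scheme computes $hf(y_0)$. For any Jacobian stage $l$, adding $\phi(Z_l)\,hf(y_0)$
to $y_1$ preserves the order, needs no new evaluation, and changes the stability
function to $\hat R$. If the scheme has no Jacobian stage and $m\ge1$, we may add
one. With Remark~\ref{rem:poly}, this proves the following statement.

\begin{theorem}[Prescribed stability function]
For $m\ge1$, the value $n(p,m)$ is attained by a scheme with any prescribed real
rational stability function of order at least $p$. In particular, it is attained
by an L-stable scheme.
\end{theorem}

For the last assertion take a subdiagonal Pad\'e approximation of sufficiently
high degree \cite[Section IV.4]{HW}.

\section{Discussion}\label{sec:discussion}

We have determined how the number of evaluations of a linearly implicit method
depends on its order and on its Jacobian budget. A single set of test problems,
whose coupling vanishes wherever the scheme evaluates a Jacobian, gives a barrier
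for the whole class. Linearized sweeps attain its leading term when
$\sqrt p\ll m\ll p$. A correction procedure based on moments and multi-point
Taylor expansions attains it up to a constant factor when $m\le\sqrt p$.

The results concern classical order and large $p$. The bound \eqref{eq:lower}
gives no information at the orders used in current software, and the
constructions have not been designed for internal stability or for stiff
convergence. The leading constants for $m=O(\sqrt p)$ and for $m$ proportional to
$p$ remain open. The barrier applies to the Rosenbrock format \eqref{eq:ros}, but
we have not shown that $O(p^{3/2})$ stages suffice in that format when all
$\gamma_{ii}$ are required to be positive.

\end{document}
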